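# The Jewett–Krieger theorem on manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every aperiodic ergodic system is isomorphic to a minimal uniquely ergodic homeomorphism of the two-torus. This answers questions of Béguin, Crovisier and Le Roux. The same holds on every closed connected manifold of dimension at least two with a fixed-point-free circle action, and on every closed connected smooth manifold of dimension at least five with zero Euler characteristic. In particular, a closed connected smooth manifold of dimension at least five admits a minimal homeomorphism if and only if its Euler characteristic vanishes.

## 1. Introduction

An *ergodic system* $(Y,\nu,S)$ is an invertible ergodic measure-preserving transformation of a standard probability space. It is *aperiodic* if $\nu$ has no atoms. A homeomorphism is *strictly ergodic* if it is minimal and uniquely ergodic.

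### Previous results

Jewett and Krieger [J, Kr] proved that every aperiodic ergodic system has a strictly ergodic model on a Cantor set.

On manifolds, the best general result I know is due to Béguin, Crovisier and Le Roux [BCL2]. On a compact manifold of dimension at least two, the class of systems with a strictly ergodic model is stable under ergodic extension. They deduced that every ergodic system with an irrational eigenvalue has such a model on $\mathbb T^2$. They raised the possibility that every aperiodic ergodic system does, and asked specifically about adding machines and Bernoulli shifts. The general realisation theorems of Lind–Thouvenot [LT] and Chandgotia–Meyerovitch [CM] do not give strictly ergodic homeomorphisms of the manifold.

There is also the question of which manifolds admit a minimal homeomorphism at all. By Fuller's theorem [F], every homeomorphism of a compact polyhedron with nonzero Euler characteristic has a periodic point. Fathi and Herman [FH] constructed strictly ergodic diffeomorphisms on closed connected manifolds with a smooth locally free circle action. Further examples come from minimal flows and skew products. A characterisation was not known in dimensions above two; see [BCF, DPS].

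### New results

**Theorem A.** *Let $M$ be a closed connected manifold of dimension $d\ge2$. Suppose that either*

* *(a) $M$ admits a continuous circle action without fixed points, or*
* *(b) $M$ is smooth, $d\ge5$ and $\chi(M)=0$.*

*Then every aperiodic ergodic system is isomorphic to a strictly ergodic homeomorphism of $M$.*

There is no restriction on spectrum or entropy, and aperiodicity is clearly necessary. The case $M=\mathbb T^2$ answers the three questions of [BCL2]. The torus and the Klein bottle satisfy (a), so Fuller's theorem gives the following.

**Corollary B.** *For a closed connected smooth manifold $M$ of dimension $2$ or at least $5$, the following are equivalent.*

1. *$\chi(M)=0$.*
2. *$M$ admits a minimal homeomorphism.*
3. *$M$ admits a strictly ergodic homeomorphism.*
4. *Every aperiodic ergodic system has a strictly ergodic model on $M$.*

For these manifolds, the extension hypothesis of [BCL2] disappears, and the assumed existence of a strictly ergodic homeomorphism is replaced by the necessary condition $\chi(M)=0$. The result applies, for example, to closed hyperbolic manifolds of odd dimension at least five, which have no nontrivial circle action. In dimensions three and four, and for non-smoothable manifolds, we obtain only case (a).

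### Method

Section 3 proves the conclusion of Theorem A for any manifold carrying a homeomorphism that we call *flexible*. Section 4 gives criteria for flexibility and proves (a). Section 5 proves (b).

We use approximation by conjugation [AK] and the Denjoy–Rees idea of inserting homeomorphisms into towers of discs [R, BCL1]. Lemma 2 is a variant of the general position arguments of Kulesza and Lindenstrauss [Ku, L]. Lemmas 3 and 4 are the standard marker and copying arguments of Krieger and Ornstein. Section 5 builds on Wilson's mirror-symmetric plug [W].

## 2. Preliminaries

Throughout, $M$ is a closed connected manifold of dimension $d\ge2$, with a metric of diameter $1$. A set is *$\varepsilon$-dense* if it meets every open $\varepsilon$-ball. A *disc* is the image of the closed unit ball under an open embedding $\mathbb R^d\to M$. A homeomorphism $G$ is *aperiodic* if it has no periodic point. Its set of invariant probability measures is $\mathcal M(G)$.

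For $v,v'\in M^n$ put
$$\bar d(v,v')=\frac1n\sum_{i<n}\operatorname{dist}(v_i,v_i'),\qquad \operatorname{emp}(v)=\frac1n\sum_{i<n}\delta_{v_i}.$$
For probability measures, $\|m-m'\|$ is the supremum of $|\int f\,dm-\int f\,dm'|$ over $1$-Lipschitz $f$. Thus $\|\operatorname{emp}(v)-\operatorname{emp}(v')\|\le\bar d(v,v')$. We write
$$[G,x]_n=(G^ix)_{0\le i<n},\qquad [\varphi,y]_n=(\varphi(S^iy))_{0\le i<n},$$
the second for a map $\varphi$ from a system $(Y,\nu,S)$ to $M$.

We will use a compactness principle. *If lower semicontinuous functions $f_r\ge0$ increase to $f$, and $\int f\,d\lambda>c$ for all $\lambda\in\mathcal M(G)$, then $\inf_\lambda\int f_r\,d\lambda>c$ for some $r$.* This holds because the maps $\lambda\mapsto\int f_r\,d\lambda$ are lower semicontinuous on the compact set $\mathcal M(G)$.

**Lemma 1.** *Let $W\subset M$ be open and connected. Given finitely many disjoint discs $Q_a\subset W$ and nonempty open sets $U_a\subset W$, some homeomorphism compactly supported in $W$ sends each $Q_a$ into $U_a$.*

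*Proof.* Since $d\ge2$, such homeomorphisms act transitively on tuples of distinct points of $W$. Choose one that sends the centre of each $Q_a$ into $U_a$. Precompose it with one that shrinks the discs sufficiently towards their centres. ∎

**Lemma 2.** *Let $G$ be aperiodic, $E\subset M$ finite and $\varepsilon>0$.*

1. *There is a closed nowhere dense set $\Sigma$, disjoint from $E$ and meeting each orbit in at most $d$ points, whose complement is a finite disjoint union of open cells of diameter $<\varepsilon$.*
2. *For each $L$ there are finitely many disjoint discs of diameter $<\varepsilon$ whose interiors contain $E$ and all but at most $d$ points of every orbit segment of length $L$.*
3. *Suppose $U\supset E$ is open and $\lambda(U)>c$ for all $\lambda\in\mathcal M(G)$. Given an open cover of $U$, there are finitely many disjoint discs in $U$, each inside a member of the cover, whose interiors contain $E$ and have total measure $>c$ for all $\lambda\in\mathcal M(G)$.*

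*Proof.* (1) By Brown's theorem [B], there is a continuous surjection $[0,1]^d\to M$ that embeds the open cube. A fine subdivision of the cube gives a closed nowhere dense set $\Sigma_0$ whose complement is a finite disjoint union of small open cells. We show that $\Sigma=k\Sigma_0$ works for a Baire-generic homeomorphism $k$ near the identity. Avoiding $E$ is an open dense condition.

Fix distinct integers $n_0,\dots,n_d$. Cover $M$ by finitely many compact sets $C$, each inside a chart $B\cong\mathbb R^d$ whose images $G^{n_j}B$ are disjoint. It suffices to prove that the open condition
$$C\cap\bigcap_{j=0}^dG^{-n_j}k\Sigma_0=\varnothing \tag{1}$$
is dense.

Given $k$, put $\Sigma^j=B\cap G^{-n_j}k\Sigma_0$. For small $r>0$, let $Z_j$ be the grid of points having some coordinate in $r(\mathbb Z+j/(d+1))$. By the pigeonhole principle, sufficiently thin neighbourhoods $Z_j^+$ of these $d+1$ grids have empty intersection.

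In each cube of $Z_j$ that meets $C$, choose a ball missing $\Sigma^j$. Expand it, fixing the boundary of the cube, until it covers the part of the cube outside $Z_j^+$. This gives a homeomorphism $g_j$, compactly supported in $B$, with $C\cap g_j\Sigma^j\subset Z_j^+$. Let $g$ equal $G^{n_j}g_jG^{-n_j}$ on $G^{n_j}B$ and the identity elsewhere. Then $gk$ satisfies (1), and $gk\to k$ as $r\to0$.

(2) Exhaust the cells by discs. The complements of their interiors decrease to $\Sigma$, so the claim follows by compactness.

(3) Choose a compact set $K$ with $E\subset K\subset U$ and $\inf_\lambda\lambda(K)>c$. The interiors of the discs in (2) have total measure at least $1-d/L$. Take $L$ large and $\varepsilon$ small, and keep the discs that meet $K$. ∎

**Lemma 3.** *Let $G$ be aperiodic, $h\ge1$ and $\varepsilon>0$. There is an open set $U$ such that $U,\dots,G^{h-1}U$ are disjoint and $h\lambda(U)>1-\varepsilon$ for all $\lambda\in\mathcal M(G)$.*

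*Proof.* Let $\mathcal A$ be the invariant algebra of Borel sets whose boundaries are null for every invariant measure. Fix $L>h/\varepsilon$. The closures of small cells from Lemma 2(1) form a cover $B_1,\dots,B_r\in\mathcal A$ with $B_s\cap G^iB_s=\varnothing$ for $0<|i|\le L$. Put $C_0=\varnothing$ and
$$C_s=C_{s-1}\cup\Big(B_s\setminus\bigcup_{|i|\le L}G^iC_{s-1}\Big).$$
Every orbit visits $C_r$ with gaps between $L+1$ and $2L+1$. Cut each excursion into blocks of length $h$, discarding the remainder. The set of starting points of blocks belongs to $\mathcal A$. Let $U$ be its interior. ∎

**Lemma 4.** *Let $\pi:(\hat Y,\xi,\hat S)\to(Y,\nu,S)$ be an extension of an aperiodic ergodic system. Let $\Phi:\hat Y\to M$ be measurable, $\mathcal P$ a finite partition of $Y$, and $h\ge1$. There are measurable maps $\varphi:Y\to M$ for which the law of $(\mathcal P(y),[\varphi,y]_h)$ is arbitrarily close in total variation to that of $(\mathcal P(\pi\omega),[\Phi,\omega]_h)$.*

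*Proof.* Take $L\gg h$. The strong Rokhlin lemma [Sh] gives a tower of height $L$ and measure close to $1$ whose base $B$ is independent of $\bigvee_{i<L}S^{-i}\mathcal P$. For each non-null atom $A$ of this partition, choose a map $B\cap A\to M^L$ whose law is that of $[\Phi,\omega]_L$ conditioned on $\pi\omega\in A$. This is possible because $\nu$ has no atoms. Its coordinates define $\varphi$ on the successive levels; elsewhere define $\varphi$ arbitrarily. Conditioned on any level $S^iB$ with $i\le L-h$, the law is exactly the required one. ∎

## 3. A realisation criterion

### 3.1. Castles and flexibility

A *castle* for $G$ is a finite family $\mathcal T=(D_j,N_j)_j$ of discs and positive integers such that the sets $G^iD_j$, $0\le i\le N_j+1$, are pairwise disjoint. We use the following terms.

* The *levels* $G^iD_j$, $0\le i<N_j$, form the *column* with *base* $D_j$ and *height* $N_j$.
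* $|\mathcal T|$ is the union of the interiors of all levels.
* The *end discs* are the sets $G^iD_j$ with $i\in\{-1,0,N_j-1,N_j\}$.
* The *word* of $u\in D_j$ is $[G,u]_{N_j}$.

The castle is *$\eta$-fine* if its heights exceed $1/\eta$, its end discs have diameter $<\eta$, every column is $\eta$-dense, and $\lambda(|\mathcal T|)>1-\eta$ for all $\lambda\in\mathcal M(G)$.

Define a compact subset of $M\times M$ by
$$\Gamma(G,\mathcal T)=\operatorname{graph}G\ \cup\ \bigcup_j\big(G^{-1}D_j\times D_j\big)\ \cup\ \bigcup_j\big(G^{N_j-1}D_j\times G^{N_j}D_j\big).$$
A *$\Gamma$-chain* is a sequence whose consecutive pairs lie in $\Gamma$.

Given homeomorphisms $k_j$ supported in $\operatorname{int}D_j$, their *insertion* is the homeomorphism $k$ equal to $G^ik_jG^{-i}$ on each level $G^iD_j$, and to the identity elsewhere. We have $kGx=Gkx$ unless $x$ is in a top level or $Gx$ is in a base, and these two cases are exclusive. Hence
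$$\operatorname{graph}(kGk^{-1})\subset\Gamma(G,\mathcal T). \tag{2}$$

**Definition.** An aperiodic homeomorphism $F$ is *flexible* if it has an ergodic measure $\mu$ with the following property. For every $\delta>0$ there are a conjugate $F'$ of $F$, uniformly $\delta$-close to $F$, and a $\delta$-fine castle for $F'$ of constant height $n$, such that for every $x\in\operatorname{supp}\mu$ the interior of every base contains a point $z$ with
$$\bar d([F',z]_n,[F,x]_n)<\delta. \tag{3}$$

By uniform continuity, flexibility is invariant under conjugacy.

**Theorem C.** *If $M$ has a flexible homeomorphism $F$, then every aperiodic ergodic system $(Y,\nu,S)$ is isomorphic to a strictly ergodic homeomorphism of $M$.*

Fix $F$ and $(Y,\nu,S)$. An *$\eta$-model* consists of a conjugate $G$ of $F$, an $\eta$-fine castle $\mathcal T=(D_j,N_j)$ for $G$, a measurable map $\varphi:Y\to M$, a probability measure $m$ on $M$, and open sets $U_j\subset\operatorname{int}D_j$. Words of points of the sets $U_j$ are called *good*. We require:

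* **(M1)** Every good word $w$ satisfies $\|\operatorname{emp}(w)-m\|<\eta$.
* **(M2)** For each $j$ there is a finite-valued measurable map $u_j:Y\to U_j$ with
$$\int\bar d\big([G,u_j(y)]_{N_j},[\varphi,y]_{N_j}\big)\,d\nu(y)<\eta .$$

### 3.2. The inductive step

**Proposition 5.** *Suppose given an $\eta$-model with $\eta\le1/2$, an open set $\Omega\supset\Gamma(G,\mathcal T)$, and a finite partition $\mathcal P$ of $Y$. There are disjoint finite sets $A_P\subset M$, $P\in\mathcal P$, such that for every $\eta^*>0$ there is an $\eta^*$-model, denoted with stars, with these properties.*

* *(a) $\Gamma(G^*,\mathcal T^*)\subset\Omega$.*
* *(b) $\int\operatorname{dist}(\varphi,\varphi^*)\,d\nu<3\eta$.*
* *(c) $\nu\{y:\varphi^*(y)\in A_{\mathcal P(y)}\}>1-2\eta$.*
* *(d) Every good word of the new model is $2\eta$-dense.*
* *(e) For some $L$, every $\Gamma(G^*,\mathcal T^*)$-chain $v$ of length $L$ satisfies $\|\operatorname{emp}(v)-m\|<3\eta$, and its open $\eta$-neighbourhood contains a good word of the old model.*

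Note that the sets $A_P$ are chosen before $\eta^*$.

*Proof.* **Step 1: an auxiliary process.** Let $\mu$ witness the flexibility of $G$. Shrink the $D_j$ slightly so that $\mu(\partial D_j)=0$, keeping the castle $\eta$-fine and the values of $u_j$ in the interior. Intersect $U_j$ with the new interior.

Perturb $u_j$, preserving (M2), so that its value determines $(\mathcal P(S^iy))_{0\le i<N_j}$. Then the finite sets
$$A_P=\{G^iu_j(y):\ j\text{ arbitrary},\ 0\le i<N_j,\ S^iy\in P\}$$
are disjoint. On $M\times Y$, with the transformation $G\times S$, define
$$\Phi(x,y)=\begin{cases}G^iu_j(S^{-i}y)&\text{if }x\in G^iD_j,\ 0\le i<N_j,\\ x&\text{if $x$ lies in no level.}\end{cases}$$
By (M2) and fineness, $\int\operatorname{dist}(\Phi(x,y),\varphi(y))\,d(\mu\times\nu)<2\eta$. Almost every ergodic component of $\mu\times\nu$ has marginals $\mu$ and $\nu$. We can therefore fix such a component $\xi$ with
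$$\int\operatorname{dist}(\Phi(x,y),\varphi(y))\,d\xi<2\eta,\qquad \xi\{\Phi(x,y)\in A_{\mathcal P(y)}\}>1-\eta. \tag{4}$$
The second inequality follows from $\mu(|\mathcal T|)>1-\eta$. Put $m^*=\Phi_*\xi$.

**Step 2: constants.** Let $N=\max N_j$. For each $j$ choose a finite set $E_j\subset\operatorname{int}D_j$ whose words together are $\eta$-dense, and put $q=\sum_j\#E_j$. Fix a finite $\eta^*/2$-dense set $B\subset M$.

By the compactness principle there is a continuous function $f$ with $0\le f\le\sum_jN_j1_{D_j}$, supported in a compact set $K\subset\bigcup_j\operatorname{int}D_j$, such that $\int f\,d\lambda>1-\eta$ for all $\lambda\in\mathcal M(G)$. Limits of empirical measures of long orbit segments are invariant. So we can fix an integer $R>2(d+1)N/\eta$ with
$$\sum_{t<R}f(G^tx)>(1-\eta)R\quad\text{for all }x\in M. \tag{5}$$

**Step 3: a tall castle.** Apply flexibility to $G$ with a small $\delta$. We obtain $G'$ and a castle of height $n$, the *tall castle*. Below, $o(1)$ denotes a quantity that tends to zero with $\delta$, uniformly in all choices made from now on.

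For small $\delta$, inequality (5) holds for $G'$, and $\mathcal T$ is also a castle for $G'$. We call it the *short castle*.

Every $G$-orbit segment of length $N+3$ contains two consecutive points lying in no level of $\mathcal T$. By compactness, these points can be chosen at a uniformly positive distance from the levels. The same then holds for $G'$, uniformly for small $\delta$. The first and last $N+3$ levels of each tall column have diameter $o(1)$. Hence, after deleting at most $N+2$ levels at each end of each tall column, we may assume that

> the end discs of the tall castle are disjoint from the levels of the short castle.

Denote the trimmed castle by $\mathcal T'=(D_l',h_l)_l$. It is still $o(1)$-fine. For density, note that deleting boundedly many sets of diameter $o(1)$ from an $o(1)$-dense set leaves an $o(1)$-dense set.

By (3), and by invariance and compactness of $\operatorname{supp}\mu$, there are finite-valued measurable maps $z_l:\operatorname{supp}\mu\times Y\to\operatorname{int}D'_l$ with
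$$\bar d\big([G',z_l(x,y)]_{h_l},[G,x]_{h_l}\big)=o(1). \tag{6}$$
Perturb them so that $z_l(x,y)$ determines $u_j(S^ty)$ for all $j$ and $0\le t<h_l$, and so that distinct values lie on distinct $G'$-orbits. Call these values *seeds*.

**Step 4: marked points.** For each seed $z=z_l(x,y)$ and each $0\le t<h_l$ with $G'^tz\in\operatorname{int}D_j$, *mark* the point $G'^tz$ and give it the *target* $u_j(S^ty)$. We make two kinds of exceptional assignment.

1. By (5), the first $qR$ points of the orbit of each seed include at least $q$ visits to $K$. So for some $j$ they include at least $\#E_j$ visits to $\operatorname{int}D_j$. Replace the targets at $\#E_j$ such visits by the points of $E_j$.
2. For each tall column and each $b\in B$, choose a point $p$ within $o(1)$ of $b$, in the interior of a level of that column of index at least $N$. Choose these points on orbits distinct from each other and from those of the seeds. If $p\in G'^i(\operatorname{int}D_j)$ with $0\le i<N_j$, mark $G'^{-i}p$ and make it its own target.

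The exceptional marked points lie in the interiors of at most $C=qR+\#B$ levels of each tall column. Call these levels *exceptional*. The constant $C$ does not depend on $\delta$.

**Step 5: insertion.** Apply Lemma 2(2) to $G'$, the length $R$ and the set of marked points. Take the discs so small that:

* each contains at most one marked point;
* each that meets $K$ or contains a marked point lies in some $\operatorname{int}D_j$;
* each that contains an exceptional marked point lies in an exceptional level.

Use Lemma 1 to choose $k_j$, supported in $\operatorname{int}D_j$, acting as follows on the discs contained there. A disc with a marked point is sent within $\delta$ of its target. Every disc without an exceptional marked point is sent into $U_j$. These requirements are compatible.

Let $k$ be the insertion of the $k_j$ in the short castle for $G'$. Put
$$G^*=kG'k^{-1},\qquad \mathcal T^*=(kD_l',h_l)_l .$$
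The map $k$ is the identity on the tall end discs, and it moves the points $p$ of Step 4 by $o(1)$. So $\mathcal T^*$ is $\eta^*$-fine for small $\delta$. By (2), the graph of $G^*$ lies in $\Gamma(G',\mathcal T)$. Since the tall end discs have diameter $o(1)$, the set $\Gamma(G^*,\mathcal T^*)$ lies within $o(1)$ of $\Gamma(G,\mathcal T)$. This proves (a).

**Step 6: proof of (e).** Let $h=\min h_l$, and let $L\ge h$ be a multiple of $R$. If $v$ is a $\Gamma(G^*,\mathcal T^*)$-chain of length $L$, then $k^{-1}v$ is a $\Gamma(G',\mathcal T')$-chain.

This chain can enter a tall column only through its base, and it then follows $G'$ to the top. It therefore makes at most $L/h+2\le3L/h$ complete or partial passages through tall columns. Every step not given by $G'$ lands in a base or starts from a top level. Cut the chain into blocks of length $R$. Apart from a proportion at most $3(C+2)R/h=o(1)$, the blocks are $G'$-orbit segments that avoid the exceptional levels.

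Consider such a block. By (5), its visits to $K$ begin disjoint passages through short columns, of total length greater than $(1-\eta)R$. Discard the at most $d$ passages that start outside the discs of Step 5, and the at most one passage that is unfinished at the end of the block. The remaining passages have total length greater than $(1-3\eta/2)R$. The map $k$ sends each of them to a sequence $[G',u]_{N_j}$ with $u\in U_j$, which is pointwise $o(1)$-close to an old good word. By (M1),
$$\|\operatorname{emp}(v)-m\|\le\eta+3\eta/2+o(1).$$
Both assertions of (e) follow.

**Step 7: the new good words.** We claim that
$$\int\bar d\big([G^*,kz_l(\omega)]_{h_l},[\Phi,\omega]_{h_l}\big)\,d\xi(\omega)=o(1). \tag{7}$$
Write $\omega=(x,y)$ and $z=z_l(\omega)$, so that $G^{*t}kz=kG'^tz$. Fix an open neighbourhood $Z$ of the union of the boundaries of the levels $G^iD_j$. By (6), all but a proportion $o(1)$ of the times $t<h_l$ satisfy both $t\ge qR+N$ and $\operatorname{dist}(G'^tz,G^tx)=o(1)$. Consider such a time with $G^tx\notin Z$. For small $\delta$ there are two cases.

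* If $G^tx$ lies in a level $G^iD_j$, then $G'^{t-i}z\in\operatorname{int}D_j$. This is a non-exceptional marked point with target $u_j(S^{t-i}y)$. Hence $kG'^tz$ is $o(1)$-close to $G^iu_j(S^{t-i}y)=\Phi(G^tx,S^ty)$.
* If $G^tx$ lies in no level, then $G'^tz$ lies in no level of the short castle. Hence $kG'^tz=G'^tz$ is $o(1)$-close to $G^tx=\Phi(G^tx,S^ty)$.

The integral in (7) is thus at most $\mu(Z)+o(1)$. Since $\mu(Z)$ can be arbitrarily small, the claim follows.

Let $U_l^*$ be the open set of points of $\operatorname{int}kD_l'$ whose word $w$ is $2\eta$-dense and satisfies $\|\operatorname{emp}(w)-m^*\|<\eta^*$. Then (M1) and (d) hold for the new model.

The first exceptional assignment makes the word of $kz$ $2\eta$-dense for every seed $z$. By (7) and the ergodic theorem for $\xi$, we have $kz_l(\omega)\in U_l^*$ outside a set of measure $o(1)$. Let $\psi_l(v)$ be the least $\bar d$-distance from $v\in M^{h_l}$ to the word of a point $kz\in U_l^*$, with $z$ a seed. Then
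$$\int\psi_l([\Phi,\omega]_{h_l})\,d\xi=o(1).$$

Now fix $\delta$ so small that these integrals are less than $\eta^*$ and all the earlier requirements hold. Apply Lemma 4 with length $\max h_l$ and a finite refinement of $\mathcal P$ on whose atoms $\varphi$ has oscillation less than $\eta/3$. If the error in total variation is small enough, the resulting map $\varphi^*$ satisfies (b) and (c), by (4). It also satisfies $\int\psi_l([\varphi^*,y]_{h_l})\,d\nu<\eta^*$ for every $l$. Choosing a minimising point $kz$ for each $y$ gives (M2). ∎

### 3.3. Proof of Theorem C

There is a $\tfrac12$-model. Indeed, apply flexibility to $F$, and take $k=\mathrm{id}$, $\Phi(x,y)=x$, $\xi=\mu\times\nu$ and $m=\mu$. Then (3) gives (7). The rest of Step 7 applies, using ergodicity of $\mu$ and omitting the density condition on words.

Choose increasing finite partitions $\mathcal P_p$ that generate the $\sigma$-algebra of $Y$. Starting with $\eta_1=1/2$, apply Proposition 5 repeatedly to obtain $\eta_p$-models $(G_p,\mathcal T_p,\varphi_p,m_p)$. At stage $p$, use $\mathcal P_p$ and an open neighbourhood $\Omega_p$ of $\Gamma(G_p,\mathcal T_p)$ such that:

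1. $\overline{\Omega_p}\subset\Omega_{p-1}$ if $p\ge2$;
2. $\operatorname{dist}(G_px,x')<\eta_p$ and $\operatorname{dist}(x,G_p^{-1}x')<\eta_p$ for $(x,x')\in\Omega_p$;
3. if $p\ge3$, then for some $L_p$ every $\Omega_p$-chain $v$ of length $L_p$ is $3\eta_{p-2}$-dense and satisfies $\|\operatorname{emp}(v)-m_{p-1}\|<3\eta_{p-1}$.

Condition 3 can be met by (d), (e) and compactness. Let $s_p\in(0,1]$ be a lower bound for the distances between the sets $A_P$, $P\in\mathcal P_p$. Choose $\eta_{p+1}\le s_p\eta_p/12$.

By conditions 1 and 2, both $(G_p)$ and $(G_p^{-1})$ converge uniformly. The limit $G$ is a homeomorphism whose graph lies in every $\Omega_p$. By condition 3, every $G$-orbit is dense, and every $G$-invariant measure lies within $3\eta_{p-1}$ of $m_{p-1}$ for all $p\ge3$. Hence $G$ is strictly ergodic.

By (b), the maps $\varphi_p$ converge in mean to a map $\varphi$, with $\int\operatorname{dist}(\varphi_p,\varphi)\,d\nu\le6\eta_p$. The maps $G_p$ have a common concave modulus of continuity $\vartheta$. Comparing consecutive terms in (M2) gives
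$$\int\operatorname{dist}\big(G_p\varphi_p(y),\varphi_p(Sy)\big)\,d\nu\le2\big(\vartheta(\eta_p)+\eta_p\big).$$
Thus $G\varphi=\varphi S$ almost everywhere, and $\varphi_*\nu$ is the invariant measure of $G$.

Finally, $\operatorname{dist}(\varphi_{p+1},\varphi)<s_p/2$ outside a set of measure at most $12\eta_{p+1}/s_p\le\eta_p$. By (c), the set $A_P$ nearest to $\varphi(y)$ identifies $\mathcal P_p(y)$ with probability at least $1-3\eta_p$. So $\varphi$ generates the $\sigma$-algebra of $Y$ modulo null sets, and it is an isomorphism. ∎

## 4. Criteria for flexibility

The next lemma makes the ends of a tower small by contracting them gradually.

**Lemma 6.** *Let $F$ be aperiodic, with an ergodic measure $\mu$. Suppose that for every $\delta>0$ there is $\ell$ such that, with $c=\ell+2$, for arbitrarily large $n$ there are finitely many connected open sets $V_j$ satisfying:*

* *(V1) The sets $F^iV_j$, $-c\le i\le n+c$, are disjoint, and $n\lambda(\bigcup_jV_j)>1-\delta$ for all $\lambda\in\mathcal M(F)$.*
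* *(V2) Each $V_j$ is a union of $\ell$ nonempty connected open sets $W$ with $\operatorname{diam}F^iW<\delta$ whenever $|i|\le c$ or $|i-n|\le c$.*
* *(V3) For each $j$, the set $\bigcup_{c\le i\le n-c}F^iV_j$ is $\delta$-dense.*
* *(V4) For each $x\in\operatorname{supp}\mu$, each $V_j$ contains a point $z$ with $\operatorname{dist}(F^iz,F^ix)<\delta$ for $0\le i<n$.*

*Then $F$ is flexible.*

*Proof.* Take $\delta<1$ and $n>4c/\delta$. By compactness, finitely many points of the sets $V_j$ suffice for (V3) and (V4). Lemma 2(3) gives disjoint discs, each inside one of the sets $W$, whose interiors contain these points and have total measure greater than $(1-\delta)/n$ for every invariant measure.

Fix $j$. Order its sets $W_1,\dots,W_\ell$ so that each after the first meets an earlier one, and choose a disc $D_j\subset W_1$. We move the centres of the discs in $V_j$ in stages.

For $r=\ell,\ell-1,\dots,2$, a homeomorphism supported in $W_r$ moves all centres currently in $W_r$ into $W_1\cup\dots\cup W_{r-1}$. A last homeomorphism, supported in $W_1$, moves them into $\operatorname{int}D_j$. Precede these $\ell$ moves by one that shrinks the discs towards their centres, within disjoint neighbourhoods each contained in some $W_r$.

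Let $\kappa_{j,s}$ be the composition of the first $s$ moves, for $0\le s\le\ell+1$. With enough shrinking, the interior of $\Delta_j=\kappa_{j,\ell+1}^{-1}D_j$ contains all the discs in $V_j$. Moreover, for $v\in V_j$, the points $\kappa_{j,s}v$ and $\kappa_{j,s+1}v$ lie in a common $W_r$.

Put
$$s(i)=\max\big(0,\ \ell+1-\operatorname{dist}(i,\{-1,0,n-1,n\})\big).$$
Let $H$ equal $F^i\kappa_{j,s(i)}F^{-i}$ on $F^iV_j$ for $-c\le i\le n+c$, and the identity elsewhere. The function $s$ vanishes at both ends of this range and changes by at most one at each step. It changes only at times covered by (V2). Therefore $\operatorname{dist}(HFx,FHx)<\delta$ for all $x$, so $F'=HFH^{-1}$ is $\delta$-close to $F$.

The castle $(D_j,n)_j$ for $F'$ has levels $HF^i\Delta_j$. Their interiors have total measure greater than $1-\delta$ for every $F'$-invariant measure. The end discs are $F^iD_j$ for $i=-1,0,n-1,n$, and they have diameter less than $\delta$. For $z\in\Delta_j$ and $c\le i\le n-c$ we have $F'^iHz=F^iz$. So the columns are $\delta$-dense, and (3) holds with $\delta+2c/n<2\delta$ in place of $\delta$. ∎

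### 4.1. The torus and the Klein bottle

Write
$$M=(\mathbb R\times\mathbb R/\mathbb Z)\big/\big((\theta,v)\sim(\theta+1,\pm v)\big),$$
with its flat metric. For irrational $\alpha$, the map $F(\theta,v)=(\theta+\alpha,v)$ is an aperiodic isometry. We check that it is flexible.

The map $p(\theta,v)=\theta-q\cos2\pi v \bmod 1$ is a fibration of $M$ over the circle, with circle fibres, and $p\circ F=p+\alpha$. Given $\delta$, fix $q$ so large that every fibre is $\delta$-dense. Choose $\ell$ so that each fibre is covered by $\ell$ open arcs of diameter less than $\delta/2$.

For large $n$, Rokhlin's lemma for the rotation gives finitely many arbitrarily short open intervals $I_j$, of total length greater than $(1-\delta)/n$, whose translates $I_j+i\alpha$, $-c\le i\le n+c$, are disjoint. Put $V_j=p^{-1}I_j$.

Every invariant measure projects to Lebesgue measure, which gives (V1). Thickening the arcs in the $\theta$-direction gives (V2). Conditions (V3) and (V4) hold because $V_j$ is $\delta$-dense and $F$ is an isometry. So Lemma 6 applies.

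### 4.2. Dimension at least three

Let $\Lambda$ be a compact $F$-invariant set. Call a path $\gamma:[0,1]\to M$ *controlled* if:

* $\sup_t\operatorname{dist}(F^i\gamma(t),\Lambda)\to0$ as $|i|\to\infty$;
* for each $\varepsilon>0$ there is $\ell_0$ such that every path $F^i\circ\gamma$, $i\in\mathbb Z$, can be cut into $\ell_0$ subpaths of diameter less than $\varepsilon$.

The cuts may depend on $i$. Concatenations of controlled paths are controlled.

**Proposition 7.** *Let $d\ge3$ and let $F$ be aperiodic. Suppose that $\Lambda$ is a continuous image of $[0,1]$, that it carries every invariant measure, and that the maps $F^i|_\Lambda$, $i\in\mathbb Z$, are equicontinuous. If a dense set of points can be joined to $\Lambda$ by controlled paths, then $F$ is flexible.*

*Proof.* We use the fact that a closed set of dimension at most $d-2$ is nowhere dense and separates no connected open subset of $M$ [HW, Ch. IV].

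First we show that *any finite family of paths can be uniformly approximated by arcs $\gamma_j$ such that all the sets $F^i\gamma_j$, $i\in\mathbb Z$, are pairwise disjoint*. Regard the family as one map $\gamma$ on a disjoint union of intervals. For disjoint closed subintervals $J,J'$ and $i\in\mathbb Z$, the condition $\gamma(J)\cap F^i\gamma(J')=\varnothing$ is open. It is also dense: make $\gamma$ piecewise linear in charts, and then perturb it near $J$ to avoid the set $F^i\gamma(J')$, which has dimension at most one. By Baire's theorem, for generic $\gamma$ an equality $\gamma(s)=F^i\gamma(t)$ forces $s=t$. Aperiodicity then forces $i=0$.

We now verify Lemma 6, for any ergodic measure $\mu$. Fix $\delta$. Paths in $\Lambda$ are controlled, so there is a controlled path $\beta$ that covers $\Lambda$ and is $\delta/2$-dense. Choose $\varepsilon$ so that subsets of $\Lambda$ of diameter less than $2\varepsilon$ keep diameter less than $\delta/2$ under all iterates. Take the corresponding $\ell_0$ for $\beta$, and put $\ell=2\ell_0+1$ and $c=\ell+2$.

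For large $n$ let $\beta_n=F^{-\lfloor n/2\rfloor}\circ\beta$. This path still covers $\Lambda$. Cut $[0,1]$ into $2\ell_0$ intervals $J$ on which both $\beta_n$ and $F^n\beta_n$ have diameter less than $\varepsilon$. Both paths approach $\Lambda$ uniformly as $n\to\infty$, while $c$ is fixed. So for large $n$,
$$\operatorname{diam}F^i\beta_n(J)<\delta\quad\text{whenever }|i|\le c\text{ or }|i-n|\le c. \tag{8}$$

Lemmas 3 and 2(3) give finitely many connected open sets $U_j$ that satisfy (V1) and are small enough to satisfy the diameter bounds in (8). Discard those that miss $\Lambda$, since they are null.

Choose arcs $\gamma_j$, with all iterates pairwise disjoint, so close to $\beta_n$ that:

* $\gamma_j$ meets $U_j$ and satisfies (8);
* $F^i\gamma_j$ is uniformly $\delta/2$-close to $F^i\beta_n$ for $0\le i<n$.

These arcs are null for every invariant measure. Let $A_j$ be the union of the arcs $F^i\gamma_{j'}$ with $|i|\le n+2c$ and $(i,j')\ne(0,j)$. The open set $U_j\setminus A_j$ is connected, meets $\gamma_j$, and has the same measure as $U_j$ for every invariant measure. By the compactness principle there are compact connected sets $C_j\subset U_j\setminus A_j$, meeting $\gamma_j$, with $n\lambda(\bigcup_jC_j)>1-\delta$ for all $\lambda\in\mathcal M(F)$.

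By construction, the compact sets $F^i(C_j\cup\gamma_j)$, $-c\le i\le n+c$, are disjoint. Let $V_j$ be the union of sufficiently small connected open neighbourhoods of $C_j$ and of the pieces $\gamma_j(J)$. Then (V1) and (V2) hold. Condition (V3) holds because $F^{\lfloor n/2\rfloor}\gamma_j$ is $\delta$-dense. Condition (V4) holds because $\beta_n$ covers $\Lambda\supset\operatorname{supp}\mu$. ∎

**Proof of Theorem A(a).** All stabilisers of the action are finite, so an irrational element $F$ of the circle acts aperiodically. If $d\ge3$, then $F$ is flexible by Proposition 7 with $\Lambda=M$. If $d=2$, then $\chi(M)=0$ by Fuller's theorem, and §4.1 applies. Theorem C completes the proof. ∎

## 5. Manifolds with zero Euler characteristic

Let $M$ be smooth, with $d\ge5$ and $\chi(M)=0$. We construct a diffeomorphism satisfying Proposition 7. All orbits of a nonsingular flow will be trapped on hypersurfaces made of periodic orbits. We then run an annulus of periodic orbits through each open family of orbits joining two traps.

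### Step 1: traps and cells

Let $T=S^3\times\{w\in\mathbb R^{d-4}:|w|\le1\}$, with the free Hopf circle action on the factor $S^3\subset\mathbb C^2$. Note that $S^3\times\mathbb R^{d-4}$ embeds as an open subset of $\mathbb R^{d-1}$, because $d\ge5$.

We use the theorems of Whitney and Grauert that $M$ has a real-analytic structure and that analytic maps and vector fields are $C^1$-dense (see [H, §2.5]). Since $\chi(M)=0$, there is a nowhere vanishing analytic vector field $X$.

As in [W], there are finitely many disjoint closed transverse $(d-1)$-balls whose interiors meet every orbit. To see this, start with a finite family that need not be disjoint. Successively cover each member by small balls, and slide these along the flow, by distinct small times, off the balls already chosen.

Each ball lies in the interior of a transverse copy of $T$ contained in a slightly larger ball. Approximate these embeddings by analytic ones, and multiply $X$ by a small constant. We obtain disjoint analytic flow boxes
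$$\{(u,w,s):u\in S^3,\ |w|\le2,\ |s|\le2\},\qquad X=\partial_s,$$
such that every orbit meets $\operatorname{int}T\times\{0\}$ in some box. By compactness it does so within bounded time, both forwards and backwards.

In each box call $T\times\{\sigma\}$, $\sigma=\pm1$, a *trap*. Give it the Hopf action if $\sigma=1$ and the inverse action if $\sigma=-1$. Let $\Theta$ be the union of the traps.

Let $Q\subset\operatorname{int}\Theta$ be the set of points whose first return to $\Theta$ lies in $\operatorname{int}\Theta$. It is open, and the return map $\varrho$ is a smooth embedding on it. It is dense, because the orbits meeting $\partial\Theta$ form a null set.

The set $Q$ is defined from compact analytic data and the flow over a bounded time interval, by Boolean operations and projections. Hence it is subanalytic. A relatively compact subanalytic set has finitely many connected components [BM]. Call the components of $Q$ the *cells* $Q_1,\dots,Q_r$.

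### Step 2: a symmetric tube in each cell

Write $B^k$ for the closed unit ball and $S^1=\mathbb R/\mathbb Z$. A Hopf circle in $S^3\times\{0\}$ lies in the interior of a smooth ball in $\operatorname{int}T$. So there are embeddings
$$\tau:S^1\times B^{d-2}\to\operatorname{int}B^{d-1},\qquad e:B^{d-1}\to\operatorname{int}T$$
such that $e\tau$ is equivariant for translation in the factor $S^1$.

Call an embedding $e'$ of $B^{d-1}$ into the interior of a trap *special* if $e'\tau$ is equivariant. Compose $e$ with the maps
$$(u,w)\mapsto(u,w_0+\varepsilon Aw)\quad\text{or}\quad(u,w)\mapsto(\bar u,w_0+\varepsilon Aw),\qquad A\in O(d-4).$$
This shows that every trap contains arbitrarily many disjoint special balls, with either orientation. Here we use $d\ge5$ again.

Choose embeddings $f_i:B^{d-1}\to Q_i$. We apply the disc theorem [H, §8.3]: in a connected oriented manifold of dimension at least two, two embeddings of a finite disjoint union of top-dimensional balls with matching orientations differ by a compactly supported isotopy. It gives diffeomorphisms $a,b$ of $\operatorname{int}\Theta$, compactly isotopic to the identity, such that all the embeddings $a^{-1}f_i$ and $b\varrho f_i$ are special and have disjoint images.

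Modify $X$ by suspending the isotopy for $a$ in the regions $\operatorname{int}T\times(\sigma+\frac14,\sigma+\frac12)$, and the isotopy for $b$ in the regions $\operatorname{int}T\times(\sigma-\frac12,\sigma-\frac14)$. The return map becomes $b\varrho a$, and the cells become $a^{-1}Q_i$. We keep the names $X$ and $Q_i$ for the new field and cells. Every orbit still meets $\operatorname{int}\Theta$ in both time directions.

The orbit segments from $a^{-1}f_i\tau(S^1\times B^{d-2})$ to their first return form a *tube*. The tubes are disjoint. Slowing $X$ in the regions where $a$ was suspended, we make the crossing time of the $i$-th tube a constant $t_i$. That tube then has coordinates
$$(\theta,v,t)\in S^1\times B^{d-2}\times[0,t_i],\qquad X=\partial_t .$$
Translation in $\theta$ agrees with the trap actions at both ends.

Let $\Lambda$ be the union of $\Theta$ and the core annuli $\{v=0\}$ of the tubes. It carries a continuous free circle action.

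*The set $\Lambda$ is connected.* For each component of $\Lambda$, consider the union of the $X$-orbits that meet the interior of one of its traps. These nonempty open sets cover $M$. If two of them intersected, their intersection would contain an orbit missing $\partial\Theta$. But successive traps met by such an orbit are joined by a cell, and hence by a core annulus. So the open sets are disjoint, and there is only one of them.

As a connected finite union of compact connected manifolds, $\Lambda$ is a continuous image of $[0,1]$.

### Step 3: the trapping flow

The tubes miss the set $\{|w|=1\}$ in every box, since each point of that set has its previous or next visit to $\Theta$ on $\partial\Theta$. Fix a small $\varepsilon>0$ such that they miss the *lateral zones* $\{1\le|w|\le1+\varepsilon\}$.

Let $O$ be the union of the tubes and the *collars* $\{|w|\le1+\varepsilon,\ |s-\sigma|\le\frac14\}$. The trap actions extend to the collars and agree with the tube actions on overlaps. Let $\zeta$ be the generator of the resulting action on $O$. Choose three functions with values in $[0,1]$.

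* The function $\rho_1$ is smooth and equals $1$ outside the collars. It vanishes exactly on $\Theta$, and to infinite order there. In each box it depends only on $(w,|s|)$, and only on $|s|$ when $|w|\le1$. In each tube it is thus a function of $t$.
* The function $\rho_2$ equals $1$ outside the tubes. In each tube it is a smooth radial function of $v$, nondecreasing in $|v|$, zero only at $v=0$, and equal to $1$ near $|v|=1$.
* The function $\beta$ is smooth, supported in $\operatorname{int}O$, and equal to $1$ near $\Lambda$. In the lateral zones it depends only on $(w,|s|)$.

The product $\rho_1\rho_2$ is smooth, because $\rho_1$ is flat on the end faces of the tubes. It vanishes exactly on $\Lambda$. Put
$$X'=\rho_1\rho_2X+\beta\zeta ,$$
and let $F$ be the time-$\alpha$ map of $X'$, with $\alpha>0$ irrational. The flow behaves as follows.

1. On $\Lambda$ it is the circle action.
2. Each *incoming region* $T\times[\sigma-\frac14,\sigma)$ is forward invariant. There $w$ and $\rho_2$ are constant along orbits, and $\dot s=\rho_1\rho_2$. So $s\to\sigma$, uniformly on compact sets disjoint from $\Lambda$. The same holds in backward time in each *outgoing region* $T\times(\sigma,\sigma+\frac14]$.
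3. Each tube is invariant. There $v$ is constant and $\dot t=\rho_1(t)\rho_2(v)$.
4. An orbit entering a lateral zone with $|w|>1$ crosses it in finite time. Its vertical speed is even in $s$ and its angular speed is odd in $s$. The rotations therefore cancel, and it exits at the same point as the $X$-orbit.
5. Elsewhere, $X'=X$.

Every $X$-orbit meets $\Theta$ in both directions. So every $X'$-orbit outside $\Lambda$ comes from an outgoing region, ends in an incoming region, and converges to $\Lambda$ in both directions. It follows that $F$ is aperiodic and that $\Lambda$ carries every invariant measure. By property 1, the iterates of $F|_\Lambda$ are equicontinuous.

### Step 4: controlled paths

For a cell $Q_i$ in the trap at height $\sigma$, put $\Sigma_i=(Q_i\times\{\sigma+\frac14\})\setminus\Lambda$. This is a connected manifold of dimension at least four with one circle removed, so it is connected. Its saturation $\mathcal U_i$ under the flow of $X'$ is open and connected.

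Every orbit outside $\Lambda$ crosses some $T\times\{\sigma+\frac14\}$, and the cells are dense in $\Theta$. Hence $\bigcup_i\mathcal U_i$ is dense in $M$. It remains to join each point of $\mathcal U_i$ to $\Lambda$ by a controlled path.

*Every path $\gamma$ in $\mathcal U_i$ is controlled.* By the definition of the cells and properties 3–5, each orbit in $\mathcal U_i$ ends in an incoming region with $|w|<1$. Choose $\kappa\in(0,\frac14)$ so that $\beta=1$ on the open forward invariant sets $\operatorname{int}T\times(\sigma-\kappa,\sigma)$. By compactness, some forward iterate of $\gamma$ lies in one of these sets. There $F^n$ rotates $u$ by $\pm n\alpha$, fixes $w$, and sends $s$ to $\sigma$ uniformly along the path. So the paths $F^n\circ\gamma$, $n\ge0$, are equicontinuous and converge uniformly to $\Lambda$. Negative times are treated in the same way.

*Some controlled path joins $\Lambda$ to $\Sigma_i$.* In the $i$-th tube choose $v_0\ne0$ so small that $\beta=1$ on $\{|v|\le|v_0|\}$. Put $\gamma(x)=(0,xv_0,\frac14)$ for $0\le x\le1$. Then $\gamma(0)\in\Lambda$, $\gamma(1)\in\Sigma_i$, and
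$$F^n\gamma(x)=\big(n\alpha,\ xv_0,\ g_n(x)\big),$$
where $g_n(x)$ is the image of $\frac14$ under the flow of $\rho_1(t)\partial_t$ at time $n\alpha\rho_2(xv_0)$.

Each $g_n$ is monotone, so these paths have uniformly bounded length. For small $x$, their points stay close to the core annulus. For $x$ bounded away from zero, they converge uniformly to an end face as $n\to\pm\infty$. Thus $\gamma$ is controlled.

Concatenating these two kinds of path verifies the last hypothesis of Proposition 7. So $F$ is flexible, and Theorem C proves Theorem A(b). ∎
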